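\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
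\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The cone theorem for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cone theorem for log canonical foliations of any rank on normal projective varieties of any dimension, without assuming that the leaves are algebraic. The main step is a subadjunction inequality, whose proof uses leafwise Wronskians and needs no resolution of the singularities of the foliation. For regular foliations, we deduce that the leafwise twisted K\"ahler--Einstein equation can be solved unless a rational curve in a leaf obstructs it.
\end{abstract}

\maketitle

\section{Introduction}

Canonical metrics and birational geometry meet in the question of when the canonical class is positive. Let $X$ be a projective manifold and $\tau$ a K\"ahler form in a real divisor class. By the theorem of Aubin and Yau, the twisted K\"ahler--Einstein equation $\Ric\omega=-\omega+\tau$ has a solution exactly when $K_X+[\tau]$ is K\"ahler. By Mori's cone theorem \cite{Mori}, only rational curves can prevent this. This paper proves the corresponding statements for foliations.

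Dervan, Murphy, Ross, Sektnan and Wang \cite{DMRSW} have recently proposed a metric geometry for a regular foliation $\cF$. It is built from a leafwise K\"ahler form, its leafwise Ricci form $\rho$, and a twisted scalar curvature. The model case is a submersion. There the behaviour of $\rho$ across the fibres enters the Weil--Petersson form on the base, and results such as Schumacher's \cite{Sch} show that negative Ricci curvature along the fibres forces a sign in the other directions. A general foliation has no base, and its leaves need not be compact. It is then unclear whether the leaves control the canonical class $K_\cF=-[\rho]$ at all, since an extremal ray on which $K_\cF$ is negative might be transverse to them. Our main result rules this out, and allows the singularities which occur in the minimal model programme.

\begin{theorem}\label{thm:cone}
Let $(\cF,\Delta)$ be a log canonical foliated pair of rank $r$ on a normal complex projective variety $X$. Let $\cR$ be the set of rational curves $C$ tangent to $\cF$ with
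$$0<-(K_\cF+\Delta)\cdot C\le 2r.$$
Then
$$\NE(X)=\NE(X)_{K_\cF+\Delta\ge0}+\sum_{C\in\cR}\R_{\ge0}[C].$$
For each ample $\R$-divisor $H$, only finitely many classes of curves in $\cR$ are negative against $K_\cF+\Delta+H$.
\end{theorem}

Here $\Delta$ is an effective $\Q$-divisor such that $K_\cF+\Delta$ is $\Q$-Cartier, and curves contained in the singular locus of $\cF$ or of $X$ count as tangent. The definitions are recalled in Section \ref{sec:prelim}. We assume nothing about $X$ beyond normality, and Theorem \ref{thm:general} also drops the log canonical hypothesis. One immediate consequence is that $K_\cF+\Delta+2rH$ is nef for every ample Cartier divisor $H$.

The cone theorem is the first step of the minimal model programme for foliations, and it was known in several cases. In rank one it goes back to Bogomolov--McQuillan \cite{BM} and McQuillan \cite{McQ}, with a version for pairs due to Cascini--Spicer \cite{CS2}. Spicer \cite{Spi} and Cascini--Spicer \cite{CS1} treat corank one on threefolds. Ambro--Cascini--Shokurov--Spicer \cite{ACSS} and Chen--Han--Liu--Xie \cite{CHLX} treat foliations whose leaves are algebraic. For $\cF=T_X$ the statement is the cone theorem for log canonical pairs \cite{Fuj}. To our knowledge, Theorem \ref{thm:cone} is new for general foliations of rank at least two in dimension at least four, even when they are regular. The arguments in rank at least two cited above pass to a good birational model of the foliation, and such models are not known to exist in general.

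The following is our application to metrics. It requires no transverse K\"ahler structure.

\begin{theorem}\label{thm:metric}
Let $\cF$ be a regular foliation of rank $r$ on a projective manifold $X$, and let $\tau$ be a K\"ahler form whose class is that of an $\R$-divisor. The following are equivalent.
\begin{enumerate}
\item[(i)] The class $K_\cF+[\tau]$ contains a leafwise K\"ahler metric $\omega$ such that $\Ric\omega=-\omega+\tau$ on every leaf.
\item[(ii)] The class $K_\cF+[\tau]$ is K\"ahler on $X$.
\item[(iii)] The class $K_\cF+[\tau]$ is positive on every rational curve contained in a leaf.
\end{enumerate}
The metric in \textup{(i)} is unique.
\end{theorem}

Such a metric has constant leafwise twisted scalar curvature, namely $S_\cF(\omega)-\Lambda_\omega\tau=-r$. It is smooth along the leaves and continuous across them, as in Candel's uniformisation of surface laminations \cite{Can}. For regular foliations we also obtain the contraction and base point free theorems (Corollary \ref{cor:contraction}). We do not prove these two statements for singular foliations.

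Our overall strategy is the one Cao and H\"oring \cite{CH} use on K\"ahler manifolds. If $K_\cF+\Delta+H$ is nef but not ample, we pass to a component $Z$ of its null locus, prove a weak form of Kawamata's subadjunction \cite{Kaw} on $Z$, and apply bend and break. The new ingredient is the subadjunction inequality, Theorem \ref{thm:subadj}. In the classical case it rests on the positivity of a moduli part, which is the algebraic counterpart of the Weil--Petersson twist. We replace this positivity by a variational argument. If the inequality fails on a curve $C$, we modify any valuation centred along $C$ by the degrees of the jet bundles on $C$, and this lowers its log discrepancy by a definite amount. No valuation can then be close to minimal, which contradicts log canonicity.

Several ideas in this argument have earlier sources. Combining degrees with a filtration follows Faltings--W\"ustholz \cite{FW}. Slopes of jets along leaves appear in \cite{Bost,BM,CP}, and Harder--Narasimhan filtrations are compared with log canonical thresholds in \cite{CoP}. The description of log discrepancies by logarithmic forms is close to Temkin's \cite{Tem}. The passage from a seminorm to a valuation is that of \cite{BGR,Ber}, and the approximation of valuations follows \cite{JM}.

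\subsection*{Organisation of the paper}
Section \ref{sec:prelim} recalls foliated pairs, expresses log discrepancies through Jacobians, and introduces leafwise Wronskians. Section \ref{sec:filt} shows that a filtration satisfying the Wronskian inequalities gives a divisorial valuation of controlled log discrepancy. In Section \ref{sec:subadj} we construct such filtrations and prove subadjunction. Section \ref{sec:cone} deduces Theorem \ref{thm:cone}, and Section \ref{sec:regular} treats regular foliations and proves Theorem \ref{thm:metric}.

\section{Preliminary material}\label{sec:prelim}

\subsection{Foliated pairs}
Let $X$ be a normal complex projective variety of dimension $n$. A \emph{foliation} of rank $r\ge1$ is a saturated subsheaf $\cF\subset T_X$ of rank $r$ which is closed under the Lie bracket. Its canonical class is defined by $\cO_X(-K_\cF)=\det\cF$. We write $\Sing\cF$ for the set of points where $X$ is singular or $\cF$ is not a subbundle. This set has codimension at least two, and $\cF$ is \emph{regular} if it is empty. A curve is \emph{tangent} to $\cF$ if it is contained in $\Sing\cF$, or if its tangent line at a general point lies in $\cF$.

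\begin{definition}
A \emph{foliated pair} $(\cF,\Delta)$ consists of a foliation and an effective $\Q$-divisor such that $K_\cF+\Delta$ is $\Q$-Cartier. Let $E$ be a prime divisor on a birational model $\pi:Y\to X$, and write $K_{\cF_Y}+\Delta_Y=\pi^*(K_\cF+\Delta)$, where $\cF_Y$ is the induced foliation. The \emph{log discrepancy} of $E$ is
$$A(E)=\iota(E)-\operatorname{coeff}_E\Delta_Y,$$
where $\iota(E)=0$ if $E$ is $\cF_Y$-invariant and $\iota(E)=1$ otherwise. We let $\Nlc(\cF,\Delta)\subset X$ be the Zariski closure of the union of the centres of all $E$ with $A(E)<0$. The pair is \emph{log canonical} if this set is empty.
\end{definition}

Fix a foliated pair and put $\cN=K_\cF+\Delta$. Choose $m\ge1$ such that $m\Delta$ is integral and $m\cN$ is Cartier. When $m$ divides $e$, we write $\cN^e$ for the line bundle $\cO_X(e\cN)$. Contraction with $\det\cF$ is a map $\Omega^r_X\to\cO_X(K_\cF)$. Since $\Delta$ is effective, its $m$-th power gives a map
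$$\Theta:(\Omega_X^r)^{\otimes m}\to\cN^m.$$

\subsection{Log discrepancies of valuations}\label{sec:val}
Let $C\to X$ be a morphism from a smooth projective curve, with graph $\Gamma\subset X\times C$, and put $\kk=\C(C)$. The generic point of $\Gamma$ is a $\kk$-point $x$ of $X_\kk$. Let $(\cO,\fm)$ be its local ring, $\widehat\cO$ the completion and $\ord$ the $\fm$-adic order. Differential operators on $X$ are extended $\cO_C$-linearly to $X\times C$. By a \emph{valuation} we mean a real valuation of $\kk(X)$ which is trivial on $\kk$ and centred at $x$. It is \emph{divisorial} if it is a positive multiple of some $\ord_E$.

Fix a generator of $\cN^m$ at $x$. We can then write $\Theta=\theta^{\otimes m}$, where $\theta$ is an $r$-vector field with coefficients in a finite extension of $\kk(X)$. For a tuple $g=(g_1,\dots,g_r)$ of rational functions, put
$$\theta(dg)=\theta(dg_1\wedge\dots\wedge dg_r),\qquad \Theta(g)=\theta(dg)^m,$$
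and define $\theta(\dlog g)$ in the same way. Then $\Theta(g)\in\cO$ whenever all $g_i$ lie in $\cO$. The value of a valuation $u$ on $\theta(dg)$ is $u(\Theta(g))/m$.

\begin{definition}
The \emph{log discrepancy} of a valuation $u$ is
$$A(u)=\sup_g\Big(\sum_i u(g_i)-u(\theta(dg))\Big)=-\inf_g u(\theta(\dlog g)).$$
\end{definition}

Here the $g_i$ range over nonzero rational functions. As $\dlog$ takes quotients to differences, it is enough to use $g_i\in\cO$.

\begin{lemma}\label{lem:A}
For $v=\ord_E$, the supremum is attained and $A(v)=A(E)$. If the image of $C$ is not contained in $\Nlc(\cF,\Delta)$, then $A(v)\ge0$ for every divisorial valuation $v$.
\end{lemma}

\begin{proof}
At the generic point of $E$ on a smooth model $Y$, the forms $\dlog g$ generate $\Omega^1_Y(\log E)$. Hence the supremum is attained, and $-mA(v)$ is the order along $E$ of $\Theta$ as a rational section of $(\Lambda^rT_Y(-\log E))^{\otimes m}\otimes\pi^*\cN^m$. Let $\theta_E$ generate $\det\cF_Y\subset\Lambda^rT_Y$. Then $\Theta$ is $\theta_E^{\otimes m}$ times a function of order $m\operatorname{coeff}_E\Delta_Y$. The order of $\theta_E$ in $\Lambda^rT_Y(-\log E)$ is $-\iota(E)$, which proves the first claim.

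For the second, spread $Y$ and $E$ out over an open subset of $C$. The order of $\Theta$ along $E$ does not change on restriction to a general fibre. This fibre is a birational model of $X$, on which the components of $E$ are centred at a point outside $\Nlc(\cF,\Delta)$.
\end{proof}

\subsection{Leafwise Wronskians}
Suppose $\theta(dg)\ne0$, and let $\xi_1,\dots,\xi_r$ be the rational vector fields in $\cF$ with $\xi_ig_j=\delta_{ij}$. They commute, because $\cF$ is closed under the bracket. For $M\ge1$ put
$$q=\binom{M+r}{r},\qquad e=\binom{M+r}{r+1}.$$
There are $q$ multi-indices $\beta\in\mathbb N^r$ with $|\beta|\le M$, and $\sum_\beta\beta_i=e$ for each $i$. We only use those $M$ for which $m$ divides $e$. There are infinitely many, and $q/e\to0$ as $M\to\infty$. The \emph{leafwise Wronskian} of order $M$ is
$$W_M(f_1,\dots,f_q)=\det(\xi^\beta f_i)_{\beta,i}\cdot\theta(dg)^e.$$

Changing $g$ changes the operators $\xi^\beta$ by a block triangular matrix, whose determinant is the $e$-th power of the leafwise Jacobian. Thus $W_M$ does not depend on $g$. It takes regular functions to regular sections of $\cN^e$ away from $\Sing\cF$, and hence everywhere by normality. So $W_M:\cO_X\times\dots\times\cO_X\to\cN^e$ is a multilinear differential operator of total order at most $re$.

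If $x\notin\Sing\cF$, the formal Frobenius theorem gives an $\cF$-stable ideal $\fp\subset\widehat\cO$ defining the smooth formal leaf through $x$. We write $\ord_\fp$ for the $\fp$-adic order. If $x\in\Sing\cF$, we put $\fp=0$ and $\ord_\fp=0$.

\begin{lemma}\label{lem:W}
The leafwise Wronskians have the following properties.
\begin{enumerate}
\item[(i)] If $\theta(dg)\neq0$, the Wronskian of the monomials $g^\beta$ with $|\beta|\le M$ is a nonzero rational multiple of $\Theta(g)^{e/m}$.
\item[(ii)] $\ord W_M(f)\ge\sum\ord f_i-re$ for $f_i\in\widehat\cO$.
\item[(iii)] $\ord_\fp W_M(f)\ge\sum\ord_\fp f_i$ for $f_i\in\widehat\cO$.
\item[(iv)] $v(W_M(f))\ge\sum v(f_i)-eA(v)$ for every divisorial valuation $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the matrix is triangular, with diagonal entries $\beta!$. Part (ii) holds for every multilinear differential operator of total order at most $re$. For (iii), assume $x\notin\Sing\cF$ and choose $g$ so that the $\xi_i$ are regular at $x$. They then preserve all powers of $\fp$.

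For (iv), choose $g$ attaining $A(v)$ and put $\zeta_i=g_i\xi_i$. The function $\zeta_if/f$ is the quotient by $\theta(\dlog g)$ of the same expression with $g_i$ replaced by $f$. Therefore $v(\zeta_if)\ge v(f)$. Since $\zeta^\beta$ equals $g^\beta\xi^\beta$ up to terms of lower order, we have
$$W_M(f)=\det(\zeta^\beta f_i)\cdot\theta(\dlog g)^e,$$
and (iv) follows.
\end{proof}

\section{From filtrations to valuations}\label{sec:filt}

We keep the notation of Section \ref{sec:val}. Fix derivations $\partial_1,\dots,\partial_n$ of $\cO$ over $\kk$ which are linearly independent over $\kk(X)$. A valuation $u$ is \emph{tame} if there is a constant $D$ such that $u(\partial_if)\ge u(f)-D$ for all $i$ and $f$. Divisorial valuations are tame, since every derivation is a rational multiple of a logarithmic one.

\subsection{Filtrations}
A \emph{filtration} is a function $\chi:\cO\to[0,\infty]$ such that $\chi(0)=\infty$, $\chi(1)=0$ and
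$$\chi(f+g)\ge\min(\chi(f),\chi(g)),\qquad\chi(fg)\ge\chi(f)+\chi(g).$$
It is \emph{homogeneous} if $\chi(f^k)=k\chi(f)$ for all $k\geq1$. For an ideal $\fa$, we write $\chi(\fa)$ for the infimum of $\chi$ on $\fa$.

\begin{proposition}\label{prop:valuation}
Let $\chi$ be a filtration which is bounded above by some valuation, and which satisfies $\chi(\fm^k)>0$ for some $k$. Suppose that there are $a,D\in\R$ such that, for all $M$, all $i$ and all arguments,
$$\chi(W_M(f_1,\dots,f_q))\ge\sum_j\chi(f_j)-ea,\qquad\chi(\partial_if)\ge\chi(f)-D.$$
Then there is a tame valuation $u\ge\chi$ with $A(u)\le a$.
\end{proposition}

\begin{proof}
We consider homogeneous filtrations $\psi\ge\chi$ such that
\begin{equation}\label{eq:star}
\psi(\Theta(g))\ge m\Big(\sum_i\psi(g_i)-a\Big),\qquad\psi(\partial_if)\ge\psi(f)-D
\end{equation}
for all $g\in\cO^r$ and $f\in\cO$. We show that one exists and that a maximal one is a valuation.

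\emph{Step 1.} Put $\psi(f)=\lim_k\chi(f^k)/k=\sup_k\chi(f^k)/k$. This is a homogeneous filtration \cite[\S1.3.2]{BGR}, and it is finite on nonzero elements. Fix $g$ with $\Theta(g)\ne0$, and fix $\delta>0$. There is a constant $c_\delta$ such that $\chi(g_i^j)\ge j(\psi(g_i)-\delta)-c_\delta$ for all $i$ and $j$. By Lemma \ref{lem:W}(i),
$$\frac em\,\psi(\Theta(g))\ge\chi\big(\Theta(g)^{e/m}\big)\ge e\sum_i(\psi(g_i)-\delta)-rqc_\delta-ea.$$
Divide by $e$, let $M\to\infty$, and then let $\delta\to0$. This gives the first inequality in \eqref{eq:star}.

The second follows in the same way. Indeed, with $e=M(M+1)/2$, the determinant $\det(\partial_i^{\,j}f^l)_{0\le j,l\le M}$ is a nonzero rational multiple of $(\partial_if)^e$. On the other hand, $\chi$ is at least $\sum_l\chi(f^l)-eD$ on each term of its expansion.

\emph{Step 2.} Let $\psi$ be any homogeneous filtration satisfying \eqref{eq:star}, and let $h\in\cO$ have $\psi(h)<\infty$. Define
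$$\psi_h(f)=\lim_{k\to\infty}\big(\psi(fh^k)-k\psi(h)\big).$$
The sequence is nondecreasing. Its limit is a homogeneous filtration with $\psi_h\ge\psi$ and $\psi_h(fh)=\psi_h(f)+\psi(h)$.

We claim that $\psi_h$ satisfies \eqref{eq:star}. By the Leibniz rule,
$$\Theta(g_1h^k,\dots,g_rh^k)=h^{m(kr-1)}P(k),$$
where $P$ is a polynomial of degree at most $m$ with coefficients in $\cO$, and $P(0)=h^m\Theta(g)$. For $k\ge k_0\geq1$, the inequality \eqref{eq:star} for $\psi$ gives
$$\psi_h(P(k))\ge m\Big(\sum_i\big(\psi(g_ih^{k_0})-k_0\psi(h)\big)-a\Big)+m\psi(h).$$
Now $P(0)$ is a $\Q$-linear combination of $P(k_0),\dots,P(k_0+m)$, so it obeys the same bound. Letting $k_0\to\infty$ proves the first inequality for $\psi_h$. The same computation with $r=m=1$ proves the second.

\emph{Step 3.} Choose a nonzero $h_0\in\cO$ such that $\cO[1/h_0]$ is regular and the $\partial_i$ generate its module of derivations. Let $t$ be the value at $h_0$ of the filtration from Step 1. Consider the homogeneous filtrations $\psi\ge\chi$ which satisfy \eqref{eq:star} and $\psi(fh_0)=\psi(f)+t$ for all $f$. By Steps 1 and 2, this set is nonempty and is preserved by $\psi\mapsto\psi_h$. It is also closed under suprema of chains, so it has a maximal element $u$.

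Maximality gives $u_h=u$ whenever $u(h)<\infty$. Hence $u(fh)=u(f)+u(h)$ for all $f$ and $h$. The prime ideal $\{u=\infty\}$ is stable under the $\partial_i$ and does not contain $h_0$. In characteristic zero this forces it to be zero. Thus $u$ extends to a valuation of $\kk(X)$, which is centred at $x$ because $u(\fm)>0$. By \eqref{eq:star}, it is tame and $A(u)\le a$.
\end{proof}

\subsection{Divisorial approximation}
Tameness lets us return to divisors without resolving the singularities of $\cF$.

\begin{lemma}\label{lem:approx}
Let $u$ be a tame valuation with $A(u)<\infty$, let $\fa$ be an $\fm$-primary ideal, and let $\delta>0$. Then there is a divisorial valuation $v$ with $A(v)\le A(u)+\delta$ and $v(\fa)\ge u(\fa)-\delta$.
\end{lemma}

\begin{proof}
Consider smooth projective models $Y$ of $X_\kk$ with a simple normal crossing divisor $B$. At the centre of $u$ on $Y$, the sheaf $\Omega^1_Y(\log B)$ has a basis $\dlog y_1,\dots,\dlog y_n$, made from equations of components of $B$ and from units. Put
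$$b(Y,B)=-u\big(\det(\partial_iy_j/y_j)\big).$$
This does not depend on the basis, and it is at most $nD$ by tameness. Choose $(Y,B)$ for which it is within $\delta/3$ of its supremum. For each subset $J\subset\{1,\dots,n\}$ of size $r$, put $\eta_J=\bigwedge_{j\in J}\dlog y_j$. Then $u(\theta(\eta_J))\ge-A(u)$.

Take a higher model $(Y',B')$ such that $B'$ contains the preimage of $B$ and the exceptional locus over $Y$. We also arrange that $\fa$, $\fm$ and the nonzero functions $\theta(\eta_J)^m$ are monomial with respect to $B'$. The logarithmic Jacobian $\mathfrak j$ of $(Y',B')\to(Y,B)$ is then monomial too, and
$$u(\mathfrak j)=b(Y',B')-b(Y,B)\le\delta/3.$$

Let $v$ be a monomial valuation along the components of $B'$ through the centre of $u$, with positive rational weights close to the values of $u$ on these components. It is a multiple of some $\ord_E$, and it is centred at $x$ since $v(\fm)>0$. If the weights are close enough, then
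$$v(\fa)\ge u(\fa)-\delta,\qquad v(\mathfrak j)\le2\delta/3,\qquad v(\theta(\eta_J))\ge-A(u)-\delta/3.$$
At the generic point of $E$, the forms $\dlog y_j$ span a sublattice of $\Omega^1(\log E)$. Since $E$ is toroidal over $(Y',B')$, this inclusion has determinant $\mathfrak j$. By the theory of elementary divisors, the $\eta_J$ span a lattice containing $\mathfrak j\cdot\Omega^r(\log E)$. Hence
\[A(v)\le-\min_Jv(\theta(\eta_J))+v(\mathfrak j)\le A(u)+\delta.\qedhere\]
\end{proof}

\section{Subadjunction}\label{sec:subadj}

\subsection{The statement}
Let $L$ be a Cartier divisor on $X$, and let $\fb$ be the base ideal of $|L|$. Let $Z$ be an irreducible component of the base locus which has positive dimension and is not contained in $\Nlc(\cF,\Delta)$. We allow $Z=X$. Let $\nu:Z'\to Z$ be the normalisation.

If $Z\not\subset\Sing\cF$, let $\cG\subset T_{Z'}$ be the saturated subsheaf which is generically equal to $\cF\cap T_Z$. Otherwise put $\cG=T_{Z'}$. In both cases $\cG$ is closed under the bracket, although it may be zero.

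Let $Z^\circ$ be the set of smooth points of $Z$ outside $\Nlc(\cF,\Delta)$ and the other components of the base locus. When $Z\not\subset\Sing\cF$, we also remove $\Sing\cF$ and the locus where $\cF\cap T_Z$ does not have its generic dimension.

\begin{theorem}\label{thm:subadj}
Let $C\subset Z'$ be a smooth projective curve meeting $\nu^{-1}(Z^\circ)$, along which $Z'$ is smooth and $\cG$ is a subbundle. Put $\mu=\max(0,\mu_{\max}(\cG|_C))$, with $\mu=0$ if $\cG=0$. If $L\cdot C\le0$, then
$$(K_\cF+\Delta)\cdot C\ge-r\mu.$$
\end{theorem}

As usual, $\mu_{\max}$ is the largest slope of a nonzero subbundle. In particular, if $\cF$ is generically transverse to $Z$, in the sense that $\cG=0$, then $K_\cF+\Delta$ is nonnegative on $C$.

The proof takes the rest of this section. Suppose that $\cN\cdot C+r\mu<0$. We use the notation of Section \ref{sec:val} for the map $C\to X$. Let $I$ be the ideal sheaf of $\Gamma$, and pull back $\fb$ and the ideal $I_Z$ of $Z$ to $X\times C$. We first fix some constants. It is essential that none of them depends on the valuation chosen afterwards.

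\begin{itemize}
\item Choose $N\ge1$ such that $I_Z^N\cO\subset\fb\cO$.
\item Choose an ample line bundle $P$ on $X\times C$ such that $I\otimes P$ and $I_Z\otimes P$ are globally generated. Put $s=P\cdot\Gamma$.
\item Let $\fc\subset\cO_{Z'}$ be the conductor of $\nu$, and write $\fc\cdot\cO_C=\cO_C(-R)$. Let $g_C$ be the genus of $C$. Choose $k\geq1$ so large that
$$\mu'=\mu+\frac{\deg R+g_C}{k}\qquad\text{satisfies}\qquad\kappa=-(\cN\cdot C+r\mu')>0.$$
\item Put $\ell=2Nk$, $\ \eps=1/(s\ell(k+1))$ and $\fa=\fb\cO+\fm^\ell$.
\item Choose generically independent sections of $T_X\otimes P_1$, for an ample line bundle $P_1$ on $X$. After trivialising $P_1$ at $x$, these give the derivations $\partial_1,\dots,\partial_n$ of Section \ref{sec:filt}.
\end{itemize}

The theorem will follow from the next statement.

\begin{proposition}\label{prop:improve}
Let $v$ be a divisorial valuation with $v(\fa)\ge1$. Then there is a tame valuation $u$ with $u(\fa)\ge1$ and $A(u)\le A(v)-\eps\kappa$.
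\end{proposition}

\subsection{Heavy subspaces}
Let $\cM$ be a line bundle on $X\times C$, and let $\widehat\cM$ be its completed stalk at $x$. A $\kk$-subspace $S\subset\widehat\cM$ is \emph{open} if it contains $\fm^j\widehat\cM$ for some $j$. In that case the local sections of $\cM$ along $\Gamma$, reduced modulo $S$, form a torsion-free coherent sheaf on $C$. This is a vector bundle $\cM/S$ with generic fibre $\widehat\cM/S$.

For $f\notin S$, let $\deg_Sf$ be the degree of the line subbundle of $\cM/S$ spanned by $f$. A nonzero map of line bundles cannot lower the degree, so
\begin{equation}\label{eq:mono}
\deg_{S'}f\le\deg_Sf\qquad\text{if }S'\subset S\text{ and }f\notin S.
\end{equation}
We can now fix the last constant. Choose finitely many elements of $\fp\fm^{k-1}$ which form a basis of its image in $\widehat\cO/\fm^{k+1}$. Choose $\Lambda\ge0$ such that $\deg_{\fm^{k+1}}f\ge-\Lambda$ for each of them.

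Let $v$ be as in Proposition \ref{prop:improve}, extended to $\widehat\cO$ by continuity. Then
\begin{equation}\label{eq:v}
v(\fb)\ge1,\qquad v(I_Z)\ge1/N,\qquad v(\fm)\ge1/\ell>\eps s.
\end{equation}
Trivialising $\cM$ at $x$, we define the \emph{weight} of a nonzero $f\in\widehat\cM$ to be
$$w(f)=v(f)+\eps\mu'\ord f+\eps\Lambda\ord_\fp f,$$
and we put $w(0)=\infty$.

\begin{definition}
An open subspace $S\subset\widehat\cM$ is \emph{$t$-heavy} if, for every open subspace $S'\subsetneq S$, there is an $f\in S\setminus S'$ with
$$w(f)+\eps\deg_{S'}f\ge t.$$
\end{definition}

A sum of two $t$-heavy subspaces is $t$-heavy. Indeed, a proper open subspace $S'$ of the sum fails to contain one of the summands, and we apply \eqref{eq:mono} to the intersection of $S'$ with that summand. The basic examples come from ideals.

\begin{lemma}\label{lem:ideal}
Let $J$ be an ideal sheaf and $Q$ a line bundle on $X\times C$ such that $J\otimes Q$ is globally generated. If an open subspace $S'\subset\widehat\cM$ does not contain $J\widehat\cM$, then some $f\in J\widehat\cM\setminus S'$ satisfies
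$$w(f)+\eps\deg_{S'}f\ge v(J)+\eps(\cM\cdot\Gamma-Q\cdot\Gamma).$$
\end{lemma}

\begin{proof}
Let $j$ be the largest integer with $J\fm^j\widehat\cM\not\subset S'$. The nonzero map $JI^j\cM\to\cM/S'$ factors through $JI^j\cM/JI^{j+1}\cM$. This sheaf is a quotient of a sum of copies of $(\cM\otimes Q^{-1}\otimes P^{-j})|_\Gamma$, and one of these copies maps nontrivially. Lift a generator of its generic fibre to $f\in J\fm^j\widehat\cM$. Then
$$\deg_{S'}f\ge\cM\cdot\Gamma-Q\cdot\Gamma-js,\qquad w(f)\ge v(J)+jv(\fm).$$
The claim follows from \eqref{eq:v}.
\end{proof}

In particular, $\widehat\cM$ itself is $\eps(\cM\cdot\Gamma)$-heavy, and for any $t$ the subspace $\fm^j\widehat\cM$ is $t$-heavy when $j$ is large. We next show that heaviness behaves well under multilinear operators.

\begin{lemma}\label{lem:multi}
Let $B:\cM_1\times\dots\times\cM_p\to\cM$ be an $\cO_C$-multilinear differential operator between line bundles on $X\times C$. Suppose that $w(B(f))\ge\sum w(f_i)-a$ for all $f_i\in\widehat\cM_i$. If each $S_i\subset\widehat\cM_i$ is $t_i$-heavy, then $B(S_1,\dots,S_p)$ is contained in a $(\sum t_i-a)$-heavy subspace.
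\end{lemma}

\begin{proof}
Put $t=\sum t_i-a$. Let $S$ be the span of $B(S_1,\dots,S_p)$ and $\fm^j\widehat\cM$, with $j$ large, and let $S'\subsetneq S$ be open. If $\fm^j\widehat\cM\not\subset S'$, Lemma \ref{lem:ideal} supplies the required element. So assume that $B(S_1,\dots,S_p)\not\subset S'$.

We choose $f_1,\dots,f_p$ in turn. Suppose that $B(f_1,\dots,f_{i-1},S_i,\dots,S_p)\not\subset S'$, and put
$$S_i'=\{f\in S_i:\ B(f_1,\dots,f_{i-1},f,S_{i+1},\dots,S_p)\subset S'\}.$$
This is a proper subspace of $S_i$, and it is open because $B$ has finite order. Choose $f_i\in S_i\setminus S_i'$ with $w(f_i)+\eps\deg_{S_i'}f_i\ge t_i$. At the end of this process, $f=B(f_1,\dots,f_p)$ lies in $S\setminus S'$.

Let $L_i\subset\cM_i/S_i'$ be the line subbundle spanned by $f_i$. Near any point of $C$, a generator of $L_i$ lifts to a local section $h_i$ of $\cM_i$. We have $h_i\equiv c_if_i$ modulo $S_i'$ for some $c_i\in\kk$, and in particular $h_i\in S_i$. Replacing $h_1,\dots,h_p$ in this order, we find
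$$B(h_1,\dots,h_p)\equiv c_1\cdots c_p\,f\pmod{S'}.$$
The left side is a regular section of $\cM$. Thus $B$ induces a nonzero morphism from $L_1\otimes\dots\otimes L_p$ to the line subbundle of $\cM/S'$ spanned by $f$. It follows that $\deg_{S'}f\ge\sum\deg_{S_i'}f_i$, and hence that $w(f)+\eps\deg_{S'}f\ge t$.
\end{proof}

The following lemma is the only place where the slopes of $\cG$ enter.

\begin{lemma}\label{lem:power}
The subspace $S=\fm^k\widehat\cO+I_Z\widehat\cO$ is $(k/\ell)$-heavy.
\end{lemma}

\begin{proof}
Let $S'\subsetneq S$ be open. There are four cases.

If $S'$ does not contain $I_Z\widehat\cO$, we use Lemma \ref{lem:ideal} and the inequality $1/N-\eps s\ge1/(2N)=k/\ell$. If $S'$ does not contain $\fm^{k+1}\widehat\cO$, we use Lemma \ref{lem:ideal} and the identity $(k+1)(1/\ell-\eps s)=k/\ell$.

Suppose that $S'$ contains both of these ideals, but not $\fp\fm^{k-1}$. Then it omits one of the elements $f$ used to define $\Lambda$. This element has $w(f)\ge k/\ell+\eps\Lambda$, and $\deg_{S'}f\ge-\Lambda$ by \eqref{eq:mono}.

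Suppose finally that $S'$ contains all three ideals. The map $\cO_{X\times C}\to\cO_{X\times C}/S'$ then factors through $\cO_{Z\times C}$. Let $I'$ be the ideal of the graph of $C$ in $Z'\times C$. By the definition of the conductor, the direct image of $\fc I'^k$ is a subsheaf of $\cO_{Z\times C}$. Its map to the bundle $\cO_{X\times C}/S'$ kills $\fc I'^{k+1}$. Since the target is torsion-free, we obtain a map
$$\cO_C(-R)\otimes\Sym^k\Omega^1_{Z'}|_C\to\cO_{X\times C}/S',$$
whose image has generic fibre $S/S'\ne0$.

The differentials of elements of $\fp$ span the annihilator of $\cG$ in the cotangent space of $Z$ at $x$. As $\fp\fm^{k-1}\subset S'$, our map factors through $\cO_C(-R)\otimes\Sym^k\cG^*|_C$. Symmetric powers preserve semistability in characteristic zero, so the image has slope at least $-k\mu-\deg R$. By Riemann--Roch, the image contains a line bundle of degree at least
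$$-k\mu-\deg R-g_C=-k\mu'.$$
Lift a generator of this line bundle to $f\in\fm^k$. Then $\deg_{S'}f\ge-k\mu'$ and $w(f)\ge k/\ell+\eps k\mu'$, as required.
\end{proof}

\subsection{The proof of subadjunction}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
For $f\in\cO$, define
$$\chi(f)=\sup\{t:\ f\text{ lies in a $t$-heavy subspace of }\widehat\cO\}.$$
Since $\widehat\cO$ is $0$-heavy, we have $\chi\ge0$. Sums of heavy subspaces are heavy, so $\chi(f+g)\ge\min(\chi(f),\chi(g))$. Lemma \ref{lem:multi}, applied to multiplication, gives $\chi(fg)\ge\chi(f)+\chi(g)$.

We claim that $\chi$ is bounded above by a multiple of $v$. Write $v$ as a multiple of $\ord_E$, where $E$ is a prime divisor on a smooth projective model of $X\times C$, and let $p:E\to C$ be the projection. Let $f\ne0$ lie in a $t$-heavy subspace $S$, and put $S'=S\cap\{v>v(f)\}$. There is then an $f'\in S$ with $v(f')\le v(f)$ and $t\le w(f')+\eps\deg_{S'}f'$. We bound the two terms in turn.

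As $\ord_\fp\le\ord\le\ell v$, the weight $w(f')$ is at most a fixed multiple of $v(f)$. Next, put $i=\ord_Ef'$. By \eqref{eq:mono}, the degree $\deg_{S'}f'$ is at most the degree $d$ of the line bundle spanned by $f'$ modulo $\{\ord_E>i\}$. This line bundle embeds in $p_*\cO_E(-iE)$. Hence $-iE|_E$ minus $d$ times a fibre of $p$ is numerically equivalent to an effective divisor. Intersecting with a power of an ample class on $E$ bounds $d$ by a fixed multiple of $i$. This proves the claim. In particular $\chi(1)=0$, so $\chi$ is a filtration.

We now check the other hypotheses of Proposition \ref{prop:valuation}. Consider the operator
$$\cN^{-e}\times\cO_{X\times C}\times\dots\times\cO_{X\times C}\to\cO_{X\times C},\qquad(\sigma,f_1,\dots,f_q)\mapsto\sigma W_M(f_1,\dots,f_q).$$
By Lemma \ref{lem:W}, it lowers weights by at most $e(A(v)+\eps r\mu')$. The completed stalk of $\cN^{-e}$ is $(-\eps e\,\cN\cdot C)$-heavy. Lemma \ref{lem:multi} therefore gives
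$$\chi(W_M(f))\ge\sum\chi(f_i)-e\big(A(v)+\eps r\mu'+\eps\,\cN\cdot C\big)=\sum\chi(f_i)-e(A(v)-\eps\kappa).$$
Similarly, the operators $(\sigma,f)\mapsto\sigma\partial_if$, with $\sigma$ a section of $P_1^{-1}$, lower weights by a bounded amount. So $\chi(\partial_if)\ge\chi(f)-D$ for some $D$.

Lemma \ref{lem:power} gives $\chi(\fm^k)\ge k/\ell$. Moreover, $\fb\otimes L$ is globally generated and $L\cdot C\le0$. By Lemma \ref{lem:ideal}, the subspace $(\fb+\fm^j)\widehat\cO$ is therefore $1$-heavy for large $j$, so $\chi(\fb)\ge1$.

Proposition \ref{prop:valuation} now provides a tame valuation $u\ge\chi$ with $A(u)\le A(v)-\eps\kappa$. It has $u(\fb)\ge1$ and $u(\fm)\ge1/\ell$, and hence $u(\fa)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subadj}]
Let $c$ be the infimum of $A(v)$ over the divisorial valuations with $v(\fa)\ge1$. Such valuations exist because $\fa\subset\fm$, and $c\ge0$ by Lemma \ref{lem:A}.

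Given $0<\delta<1$, choose such a $v$ with $A(v)\le c+\delta$. Proposition \ref{prop:improve} and Lemma \ref{lem:approx} produce a divisorial valuation $v'$ with
$$v'(\fa)\ge1-\delta,\qquad A(v')\le c+2\delta-\eps\kappa.$$
Applying the definition of $c$ to $v'/(1-\delta)$ gives $(1-\delta)c\le c+2\delta-\eps\kappa$. The positive number $\eps\kappa$ does not depend on $\delta$, so we reach a contradiction as $\delta\to0$.
\end{proof}

\begin{remark}
The individual valuations may become arbitrarily complicated as $\delta\to0$, and we do not claim that the infimum $c$ is attained by a divisor. This is why Proposition \ref{prop:improve} has to give an improvement of fixed size.
\end{remark}

\section{The cone theorem}\label{sec:cone}

We use two known results. The first is the bend and break theorem for foliations of Bogomolov--McQuillan \cite[Main Theorem]{BM}, which builds on work of Miyaoka \cite{Miy}.

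\begin{theorem}\label{thm:BM}
Let $\cG_1$ be a foliation on a normal projective variety. Let $C$ be a smooth projective curve disjoint from $\Sing\cG_1$ such that $\cG_1|_C$ is ample, and let $D$ be a nef $\R$-divisor. Then through a general point of $C$ there is a rational curve $\Sigma$ tangent to $\cG_1$ with
$$D\cdot\Sigma\le2\operatorname{rank}(\cG_1)\,\frac{D\cdot C}{-K_{\cG_1}\cdot C}.$$
\end{theorem}

The second is Birkar's form of Nakamaye's theorem \cite{Bir}. It states that the augmented base locus $\mathbf B_+(\alpha)$ of a nef $\R$-divisor $\alpha$ on a projective variety is the closure of the union of the positive-dimensional subvarieties on which $\alpha$ is not big. By Kodaira's lemma, $\alpha$ is then not big on any irreducible component of $\mathbf B_+(\alpha)$.

Let $\cR$ be the set of curves defined in Theorem \ref{thm:cone}.

\begin{proposition}\label{prop:curve}
Let $H$ be an ample $\R$-divisor such that $\alpha=K_\cF+\Delta+H$ is nef. Let $Z$ be an irreducible component of $\mathbf B_+(\alpha)$ which is not contained in $\Nlc(\cF,\Delta)$. Then $Z$ contains a curve $\Sigma\in\cR$ with $\alpha\cdot\Sigma=0$.
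\end{proposition}

\begin{proof}
By the definition of $\mathbf B_+(\alpha)$, there are a Cartier divisor $L$ and numbers $b,\eta>0$ such that $b\alpha-L-\eta H$ is ample and $|L|$ has base locus $\mathbf B_+(\alpha)$. Let $Z'$ and $\cG$ be as in Section \ref{sec:subadj}, and put $d=\dim Z$.

The class $\alpha$ is nef and not big on $Z'$. Let $i<d$ be the largest integer with $\alpha^i\cdot H^{d-i}>0$ on $Z'$. As $t\to0$, the number $H\cdot(\alpha+tH)^{d-1}$ has exact order $t^{d-1-i}$, whereas $\alpha\cdot(\alpha+tH)^{d-1}=O(t^{d-i})$. We can therefore choose ample $\Q$-divisors $H_j$ on $Z'$ such that the classes $\gamma_j=H_j^{d-1}/(H\cdot H_j^{d-1})$ satisfy $\alpha\cdot\gamma_j\to0$. It follows that $\cN\cdot\gamma_j\to-1$, and that $L\cdot\gamma_j<0$ for large $j$.

Let $C_j$ be a general complete intersection curve for a large multiple of $H_j$, or $C_j=Z'$ if $d=1$. By the restriction theorem of Mehta--Ramanathan and Flenner \cite{Fle}, the $H_j$-Harder--Narasimhan filtration of $\cG$ restricts to that of $\cG|_{C_j}$. For large $j$, Theorem \ref{thm:subadj} shows that $\cG\ne0$ and that its maximal destabilising subsheaf $\cG_1$ satisfies
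$$\mu(\cG_1|_{C_j})\ge\frac{-\cN\cdot C_j}{r}>0.$$
Hence $\cG_1|_{C_j}$ is ample. The bracket induces a linear map $\Lambda^2\cG_1\to\cG/\cG_1$, which vanishes by comparison of slopes. Thus $\cG_1$ is a foliation, and it is regular along the general curve $C_j$.

Fix an integer $p\ge1$, and apply Theorem \ref{thm:BM} with $D=H+p\alpha$. This gives a rational curve tangent to $\cG_1$, passing through a point of $\nu^{-1}(Z^\circ)$, whose degree against $H+p\alpha$ is at most
$$2r\,\frac{1+p\,\alpha\cdot\gamma_j}{-\cN\cdot\gamma_j}.$$
This bound tends to $2r$ as $j\to\infty$. So for every $p$ there is a rational curve $\Sigma_p\subset Z$ with $(H+p\alpha)\cdot\Sigma_p\le2r+1/p$. By the definition of $\cG$, it is tangent to $\cF$.

Curves of bounded $H$-degree lie in finitely many numerical classes, so one class occurs for infinitely many $p$. A curve $\Sigma=\Sigma_p$ in this class has $\alpha\cdot\Sigma=0$ and $0<-\cN\cdot\Sigma=H\cdot\Sigma\le2r$.
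\end{proof}

Let $\NE(X)_{\Nlc}$ be the closed cone spanned by the curves in $\Nlc(\cF,\Delta)$. The following result contains Theorem \ref{thm:cone}.

\begin{theorem}\label{thm:general}
For every foliated pair on a normal projective variety,
$$\NE(X)=\NE(X)_{\cN\ge0}+\NE(X)_{\Nlc}+\sum_{C\in\cR}\R_{\ge0}[C].$$
For each ample $\R$-divisor $H$, the curves $C\in\cR$ with $(\cN+H)\cdot C<0$ have finitely many numerical classes $[C_1],\dots,[C_p]$, and
\begin{equation}\label{eq:finite}
\NE(X)=\NE(X)_{\cN+H\ge0}+\NE(X)_{\Nlc}+\sum_{i=1}^p\R_{\ge0}[C_i].
\end{equation}
\end{theorem}

\begin{proof}
The curves in question have $H\cdot C<2r$, which gives the finiteness. The right side of \eqref{eq:finite} is thus a finite sum of closed subcones of $\NE(X)$. Since $\NE(X)$ contains no line, this sum is a closed cone, which we call $V$.

Suppose that $V\ne\NE(X)$. Choose a class which is positive on $V\setminus\{0\}$ and negative somewhere on $\NE(X)$, and add the least multiple of $H$ which makes it nef. We obtain a nef class $\alpha$ which is not ample, but is positive on $V\setminus\{0\}$.

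The divisor $\cN$ is negative on every nonzero element of $\NE(X)\cap\alpha^\perp$. By Kleiman's criterion, we may rescale $\alpha$ so that $\alpha-\cN$ is ample. The same criterion shows that $\alpha$ is ample on $\Nlc(\cF,\Delta)$, so this set contains no component of the nonempty set $\mathbf B_+(\alpha)$. Proposition \ref{prop:curve} now gives $\Sigma\in\cR$ with $\alpha\cdot\Sigma=0$. But every curve in $\cR$ has its class in $V$, which is a contradiction. This proves \eqref{eq:finite}.

Finally, an $\cN$-negative extremal ray is $(\cN+H)$-negative for some ample $H$. By \eqref{eq:finite}, it either lies in $\NE(X)_{\Nlc}$ or is spanned by a curve in $\cR$. The first formula follows, because $\NE(X)$ is the convex hull of its extremal rays.
\end{proof}

\section{Regular foliations}\label{sec:regular}

We now return to the setting of \cite{DMRSW}, where $X$ is smooth and $\cF$ is regular, and we take $\Delta=0$. At any point there are units $g_1,\dots,g_r$ for which $\theta(dg)$ is a unit, so $\cF$ is log canonical. A curve is tangent to $\cF$ exactly when it lies in a leaf. Theorem \ref{thm:cone} therefore shows that $K_\cF$ is nef if no leaf contains a rational curve.

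\subsection{Contractions}
For regular foliations, the rays found in Theorem \ref{thm:cone} belong to the ordinary minimal model programme.

\begin{corollary}\label{cor:contraction}
Let $\cF$ be a regular foliation on a projective manifold $X$. Every $K_\cF$-negative extremal ray is $K_X$-negative, and so can be contracted. If $H$ is an ample $\Q$-divisor and $K_\cF+H$ is nef, then $K_\cF+H$ is semiample.
\end{corollary}

\begin{proof}
The normal bundle $T_X/\cF$ carries the Bott connection along the leaves, so it has degree zero on every curve in a leaf. Thus $K_X\cdot C=K_\cF\cdot C<0$ for all $C\in\cR$. The first claim follows from Theorem \ref{thm:cone} and the contraction theorem \cite[Theorem 3.7]{KM}.

For the second, put $\alpha=K_\cF+H$ and apply \eqref{eq:finite} with $H/2$. The face $\NE(X)\cap\alpha^\perp$ is spanned by finitely many curves in $\cR$. Hence $t\alpha-K_X$ is ample for large $t$, and the base point free theorem \cite[Theorem 3.3]{KM} applies.
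\end{proof}

\subsection{Leafwise twisted K\"ahler--Einstein metrics}
We normalise Ricci forms to represent the first Chern class, and put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. By a \emph{leafwise K\"ahler metric} in a class $\alpha$, we mean a form $\omega_0+dd^c\phi$ on the leaves which is positive on each of them. Here $\omega_0\in\alpha$ is a smooth closed $(1,1)$-form on $X$, and the function $\phi$ is continuous on $X$ together with all its leafwise derivatives.

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Put $\alpha=K_\cF+[\tau]$. Integrating $\omega$ over a rational curve in a leaf shows that (i) implies (iii).

Assume (iii), and apply \eqref{eq:finite} with $H=[\tau]/2$. The class $\alpha$ is positive on the nonzero elements of $\NE(X)_{K_\cF+H\ge0}$ and on each $C_i$. By Kleiman's criterion it is ample, which gives (ii).

Assume (ii), and choose a K\"ahler form $\omega_0\in\alpha$. The curvature $\rho$ of the metric induced by $\omega_0$ on $\det\cF$ represents $-K_\cF$. So $\rho=-\omega_0+\tau+dd^cf$ for a smooth function $f$ on $X$. It is enough to solve
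\begin{equation}\label{eq:MA}
(\omega_0+dd^c\phi)^r=e^{\phi+f}\omega_0^r
\end{equation}
along the leaves.

As $X$ is compact, the leaves and their universal covers are complete for $\omega_0$. They have uniformly bounded geometry of all orders, and all derivatives of $f$ on them are uniformly bounded. By the theorem of Cheng--Yau \cite[Theorem 4.4]{CY}, on each of these manifolds \eqref{eq:MA} has a unique solution which is bounded with all its derivatives and gives a metric uniformly equivalent to $\omega_0$. The bounds do not depend on the leaf. Let $\phi$ be the resulting function on $X$.

To prove continuity, let $x_j\to x$ in $X$, and let $\widetilde F$ be the universal cover of the leaf through $x$. By following the foliation, we map an exhaustion of $\widetilde F$ into the leaves through the $x_j$. These maps can be chosen to take the base point to $x_j$ and to converge locally smoothly to $\widetilde F\to X$. The uniform bounds show that the pullbacks of $\phi$ subconverge locally smoothly to a bounded solution of \eqref{eq:MA} on $\widetilde F$. By uniqueness, the limit is the lift of $\phi$. Thus $\phi$ and its leafwise derivatives are continuous on $X$, which proves (i).

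Finally, suppose that $\omega_0+dd^c\phi'$ is any metric as in (i). Then the function
$$\log\frac{(\omega_0+dd^c\phi')^r}{\omega_0^r}-\phi'-f$$
is continuous on $X$ and pluriharmonic on every leaf. Adding it to $\phi'$ does not change the metric, and gives a solution of \eqref{eq:MA}. The uniqueness statement of Cheng--Yau then shows that the metric is the one constructed above.
\end{proof}

\end{document}
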